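\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Nuclearity and Riesz Interpolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a separable C*-algebra is nuclear if and only if it is approximately injective in the sense of Effros and Haagerup. The same holds for separable operator systems.

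This yields a description of nuclearity in terms of order alone. Kavruk's tight Riesz interpolation property, which detects the weak expectation property, detects nuclearity once the upper and lower bounds are allowed to have coefficients in $B(\ell^2)$.

The main step concerns an arbitrary finite dimensional operator system that is not exact. We show that it has a continuum of one dimensional extensions which no separable operator system can accommodate.
\end{abstract}
\maketitle

Kavruk showed in \cite{Kav} that a unital C*-algebra $\cl A\subset B(H)$ has Lance's weak expectation property (WEP) exactly when the inequalities
$$
x_1,x_2<a<y_1,y_2,y_3,
$$
with data in $M_q(\cl A)$, can be solved in $M_q(\cl A)$ as soon as they can be solved in $M_q(B(H))$. (We write $x<y$ when $y-x\geq\eps 1$ for some $\eps>0$.) In the commutative theory interpolation says more: it characterizes the Choquet simplices, whose spaces of affine functions are the nuclear function systems. In the non-commutative theory nuclearity is WEP together with exactness, and the order theoretic description of nuclearity in \cite{Lu} takes exactness as a hypothesis. The purpose of this paper is to derive exactness from order.

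Following Effros and Haagerup \cite{EH}, a C*-algebra or operator system $\cl S$ is called \textbf{approximately injective} if, for all finite dimensional operator systems $E\subset F$, every completely positive (cp) map $E\to\cl S$ is a norm limit of restrictions of cp maps $F\to\cl S$. This is the condition on the ideal in their lifting theorem. Nuclear algebras and injective algebras satisfy it. As far as we know, it has been open whether there is a separable example that is not nuclear.

\begin{theorem}\label{A}
A separable C*-algebra, unital or not, is approximately injective if and only if it is nuclear. The same is true for separable operator systems.
\end{theorem}

The algebra $\bb B=B(\ell^2)$ shows that separability cannot be dropped. All non-nuclear examples resemble it in two ways.

\begin{theorem}\label{B}
Let $\cl S$ be a norm closed, approximately injective operator system which is not nuclear. Then there is a unital cp map from $\cl S$ onto $\ell^\infty$, and $\cl S$ does not have the local lifting property.
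\end{theorem}

We turn to interpolation. An operator system $\cl S\subset B(H)$ has the \textbf{operator tight Riesz interpolation property} (OTR-property) in $B(H)$ if the following holds for all self-adjoint $x,y$ in the algebraic tensor product $\cl S\otimes\bb B$. If some $b\in B(H)$ satisfies
$$
x<b\otimes 1<y,
$$
then some $a\in\cl S$ satisfies
$$
x<a\otimes 1<y.
$$
It has the \textbf{complete OTR-property} if this holds for $M_q(\cl S)\subset M_q(B(H))$ for every $q$. Diagonal $x$ and $y$ with finitely many distinct entries give back the TR$(k,m)$-properties of \cite{Kav}.

\begin{theorem}\label{C}
Let $\cl S\subset B(H)$ be a separable operator system, and let $J=\operatorname{span}\{(1,-1)\}\subset\bb B\oplus\bb B$. The following are equivalent:
\begin{enumerate}
\item $\cl S$ is nuclear;
\item $\cl S$ has the complete OTR-property in $B(H)$;
\item the natural map
$$
\cl S\otimes_{min}(\bb B\oplus\bb B)\longrightarrow\cl S\otimes_{min}\big((\bb B\oplus\bb B)/J\big)
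$$
is a complete quotient map.
\end{enumerate}
\end{theorem}

With $\bb C^2\oplus\bb C^3$ in place of $\bb B\oplus\bb B$, condition (3) is the four dimensional WEP criterion of \cite{Kav} for C*-algebras. In Section 2 we rewrite (3) as an interpolation property that refers only to the matrix order of $\cl S$. Behind these theorems is a characterization of exactness.

\begin{theorem}\label{D}
A finite dimensional operator system $E\subset B(H)$ is exact if and only if there is a separable operator system $\cl T$, with $E\subset\cl T\subset B(H)$, that has the following property. For every self-adjoint $z\in B(H)$, the inclusion $E\to\cl T$ is a norm limit of restrictions of cp maps $E+\bb Cz\to\cl T$.
\end{theorem}

The closest earlier results are these. If $F$ is required to be a matrix algebra, approximate injectivity becomes WEP \cite{GS,Lu}. Kirchberg conjectured that WEP implies the unrestricted property \cite{Ki}, and Junge and Pisier showed that it does not \cite{JP}. By Theorem \ref{A} the implication fails for \emph{every} separable non-nuclear algebra with WEP. Effros, Ozawa and Ruan proved that WEP and local reflexivity together give nuclearity \cite{EOR}. Lupini proved that an \emph{exact} operator system is nuclear if and only if its matrix amplifications have Wittstock's matricial Riesz separation property \cite{Lu,Wi}. We assume neither local reflexivity nor exactness. The other subject of \cite{Kav}, Kirchberg's conjecture on $C^*(\bb F_\infty)$, was refuted in \cite{MIP}; we do not use this.

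Several ideas in the proof are borrowed. Indexing a non-separable family by subsets of $\bb N$ comes from the Junge--Pisier theorem and its later proofs (see \cite{Pi3}), which use particular sequences of unitary matrices. Self-polar forms \cite{Wo} were applied to WEP by Haagerup (see \cite[Chp.~23]{Pi3}). Choosing a state that cannot be improved by dilation is in the spirit of \cite{DM}. The new point is that a rigid sequence of matrix states can be found in every non-exact operator system.

Section 1 collects the preliminaries. Section 2 identifies the complete OTR-property with approximate injectivity, without assuming separability. Section 3 contains two lemmas on self-polar forms. Section 4, which is the core of the paper, constructs the rigid states. The four theorems above are proved in Section 5.

\section{Preliminaries}

We write ucp for unital completely positive, and $\phi^{(p)}$ for the $p$-th amplification of $\phi$. Tensor products are algebraic and carry the minimal (spatial) order and norm. Arveson's extension theorem will be used without comment. For quotients and the local lifting property (osLLP) of operator systems we refer to \cite{KPTT,Kav}. A surjective ucp map is a complete quotient map if and only if, at each matrix level, every element $u>0$ has a positive preimage.

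\subsection{Completely positive maps} We use three standard facts.

(P1) Every cp map $\theta:M_r\to M_n$ equals $\theta(1)^{1/2}\alpha(\cdot)\theta(1)^{1/2}$ for some ucp map $\alpha$ \cite[Sec.~2.2]{BO}.

(P2) Let $\psi:F\to\cl S$ be cp with $r=\|\psi(1)\|>0$, and let $f$ be a state on $F$. Then $r^{-1}\big(\psi+f(\cdot)(r1-\psi(1))\big)$ is ucp. It is close to $\psi$ when $\psi(1)$ is close to $1$.

(P3) Call a ucp map $\Phi:B(H)\to M_n$ \textbf{elementary} if $\Phi(u)=\sum_iV_i^*uV_i$ for finitely many operators $V_i:\bb C^n\to H$. Convex combinations and finite direct sums of elementary maps are elementary. Every ucp map $B(H)\to M_n$ is a point-norm limit of elementary ones. Indeed, cp maps correspond to positive functionals on $M_n(B(H))$, and finite sums of vector functionals are weak* dense among these. Conjugating the approximating maps by $\Phi(1)^{-1/2}$ makes them unital.

\subsection{Nuclearity and exactness} An operator system is \textbf{nuclear} if its identity map is a point-norm limit of compositions $\cl S\to M_n\to\cl S$ of ucp maps. This is equivalent to (min,max)-nuclearity \cite{HP}, and for unital C*-algebras it is the usual notion.

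A finite dimensional operator system $E$ is \textbf{exact} if for every $\delta>0$ there is a ucp map $\phi:E\to M_n$ with
\begin{equation}\label{exact}
\|\phi^{(p)}(t)\|\geq(1-\delta)\|t\|\qquad\mbox{for all $p$ and all }t\in M_p(E).
\end{equation}
This is 1-exactness in the sense of \cite{Pi1}, and it agrees with the notion used in \cite{Kav}; see \cite[Sec.~5]{KPTT}.

\begin{lemma}\label{factor}
Let $E\subset B(H)$ be finite dimensional and exact, and let $\eps>0$. Then there are ucp maps $\phi:E\to M_n$ and $\psi:M_n\to B(H)$ with $\|\psi\phi-\id_E\|<\eps$.
\end{lemma}

\begin{proof}
Take $\phi$ as in (\ref{exact}). The map $\phi^{-1}:\phi(E)\to B(H)$ is unital and self-adjoint, with cb norm at most $(1-\delta)^{-1}$. Any unital self-adjoint map $\theta$ into $B(H)$ lies within $2(\|\theta\|_{cb}-1)$ of a ucp map \cite[App.~B]{BO}. Apply this to $\phi^{-1}$ with $\delta$ small, and extend the resulting ucp map to $M_n$.
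\end{proof}

\subsection{Approximate injectivity} For $\cl S\subset B(H)$ we will mostly need only the following special case.

\begin{itemize}
\item[$(*)$] If $E\subset F\subset B(H)$ are finite dimensional operator systems and $E\subset\cl S$, then the inclusion $E\to\cl S$ is a norm limit of restrictions of cp maps $F\to\cl S$.
\end{itemize}

By (P2) the maps in $(*)$ can be taken to be ucp.

\begin{proposition}\label{easy}
Nuclear operator systems and nuclear C*-algebras are approximately injective. If $\cl S$ satisfies $(*)$ and all its finite dimensional operator subsystems are exact, then $\cl S$ is nuclear.
\end{proposition}

\begin{proof}
Let $\cl S$ be nuclear and let $\varphi:E\to\cl S$ be cp. Choose cp maps $\alpha:\cl S\to M_n$ and $\beta:M_n\to\cl S$ with $\beta\alpha\varphi$ close to $\varphi$. Extend $\alpha\varphi$ to $F$ and compose with $\beta$.

For the second statement, let $E\subset\cl S$ be finite dimensional and take $\phi,\psi$ from Lemma \ref{factor}. By $(*)$ there is a ucp map $\chi:E+\psi(M_n)\to\cl S$ with $\|\chi|_E-\id_E\|<\eps$. Then $\|(\chi\psi)\phi-\id_E\|<2\eps$, and $\phi$ extends to $\cl S$.
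\end{proof}

\section{Riesz Interpolation with Operator Coefficients}

The classical hypothesis for interpolation is that $x_i<y_j$ for all $i$ and $j$. Its counterpart for operator coefficients is the following.

\begin{definition}
Let $x,y\in\cl S\otimes\bb B$ be self-adjoint. We write $x\prec y$ if there is $\eps>0$ such that
$$
(\id\otimes\alpha)(x)+\eps 1\leq(\id\otimes\beta)(y)\quad\mbox{in }M_n(\cl S)
$$
for all $n$ and all ucp maps $\alpha,\beta:\bb B\to M_n$.
\end{definition}

The next lemma is a form of Wittstock's separation theorem for $B(H)$ \cite{Wi}.

\begin{lemma}\label{witt}
Let $x,y\in B(H)\otimes\bb B$ be self-adjoint. Then $x\prec y$ if and only if $x<b\otimes1<y$ for some $b\in B(H)$.
\end{lemma}

\begin{proof}
If $b$ exists, apply $\id\otimes\alpha$ and $\id\otimes\beta$ to the two inequalities. Conversely let $x\prec y$. Since $x+\eps1\prec y-\eps1$ for small $\eps$, it is enough to find $b$ with $x\leq b\otimes1\leq y$.

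Compress $H$ and $\ell^2$ to finite dimensional subspaces, and let $x_0,y_0\in M_n\otimes M_r$ be the compressions of $x,y$. We claim that $x_0<b\otimes1<y_0$ for some $b\in M_n$. If not, the Hahn--Banach theorem gives positive functionals $f,g$ on $M_n\otimes M_r$, not both zero, with
$$
f(b\otimes1-x_0)+g(y_0-b\otimes1)\leq0\quad\mbox{for all self-adjoint }b.
$$
Hence $g(y_0)\leq f(x_0)$, and $f(b\otimes1)=g(b\otimes1)=\tr(\rho b)$ for some nonzero $\rho\geq0$.

We can write $f(b\otimes d)=\tr(b\,\theta(d)^T)$ with $\theta:M_r\to M_n$ cp. By (P1), $f=\omega\circ(\id\otimes\alpha)$, where $\alpha:M_r\to M_n$ is ucp and
$$
\omega(b\otimes d)=\tr(\rho^{1/2}b\rho^{1/2}d^T)
$$
is a nonzero positive functional on $M_n\otimes M_n$. In the same way $g=\omega\circ(\id\otimes\beta)$ with $\beta$ ucp. Now $x\prec y$ gives $g(y_0)>f(x_0)$, a contradiction.

The solutions of the compressed problems have norm at most $\max(\|x\|,\|y\|)$. Any weak* cluster point of them, as the subspaces increase, is the required $b$.
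\end{proof}

\begin{lemma}\label{compress}
Suppose that $\cl S\subset B(H)$ has the complete OTR-property. Let $K,K'$ be separable Hilbert spaces, and let $\Lambda:M_q\to B(K)$ and $\Lambda':M_q\to B(K')$ be ucp. Let $x\in\cl S\otimes B(K)$ and $y\in\cl S\otimes B(K')$ be self-adjoint. If the inequalities
$$
x<(\id\otimes\Lambda)(Z),\qquad(\id\otimes\Lambda')(Z)<y
$$
have a self-adjoint solution $Z\in B(H)\otimes M_q$, then they have one in $\cl S\otimes M_q$.
\end{lemma}

\begin{proof}
By Stinespring's theorem, $\Lambda(d)=W^*(d\otimes1)W$ for an isometry $W:K\to\bb C^q\otimes\ell^2$. Let $W'$ correspond to $\Lambda'$ in the same way. For $R>0$ define elements of $M_q(\cl S)\otimes\bb B$ by
\begin{align*}
x'&=(1\otimes W)\,x\,(1\otimes W)^*-R\,1\otimes(1-WW^*),\\
y'&=(1\otimes W')\,y\,(1\otimes W')^*+R\,1\otimes(1-W'W'^*).
\end{align*}
Let $Z$ be the given solution. Write $Z\otimes1-x'$ as a $2\times2$ operator matrix with respect to the projection $1\otimes WW^*$. Its first diagonal entry is strictly positive and independent of $R$. Its second diagonal entry is at least $R-\|Z\|$, and its off-diagonal entries have norm at most $\|Z\|$. So $x'<Z\otimes1$ for large $R$, and similarly $Z\otimes1<y'$.

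The OTR-property gives $Z_0\in M_q(\cl S)$ with $x'<Z_0\otimes1<y'$. Compressing these inequalities by $1\otimes W$ and $1\otimes W'$ shows that $Z_0$ is a solution.
\end{proof}

\begin{theorem}\label{equiv}
For any operator system $\cl S\subset B(H)$ the following are equivalent:
\begin{enumerate}
\item $\cl S$ is approximately injective.
\item $\cl S$ has the complete OTR-property in $B(H)$.
\item For every $q$ and all self-adjoint $x,y\in M_q(\cl S)\otimes\bb B$ with $x\prec y$, there is $a\in M_q(\cl S)$ with $x<a\otimes1<y$.
\item The map in Theorem \ref{C}\,(3) is a complete quotient map.
\end{enumerate}
\end{theorem}

\begin{proof}
(1)$\Rightarrow$(2): Let $x<b\otimes1<y$ with $x,y\in M_q(\cl S)\otimes\bb B$ and $b\in M_q(B(H))$. Choose a finite dimensional operator system $E\subset\cl S$ with $x,y\in M_q(E)\otimes\bb B$. Let $F$ be spanned by $E$ and the entries of $b$. Take a ucp map $\psi:F\to\cl S$ that is close to the inclusion on $E$, and apply $\psi^{(q)}\otimes\id$ to the inequalities. This moves $x$ and $y$ arbitrarily little, so $a=\psi^{(q)}(b)$ interpolates.

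(2)$\Rightarrow$(1): Let $E\subset F$ be finite dimensional and let $\varphi:E\to\cl S$ be cp. Choose a basis $g_1,\dots,g_q$ of the dual of $F$ consisting of states. Let $f_1,\dots,f_q\in F$ be the dual basis, and put $g=\sum_i g_i$. For self-adjoint $Z\in M_q(B(H))$ define
$$
\psi_Z:F\to B(H),\qquad\psi_Z(f)=\sum_ig_i(f)Z_{ii}.
$$
Choose a sequence of strictly positive elements $t_k\in M_{p_k}(F)$ that contains a dense subset of $M_p(F)^+$ for every $p$. The matrices $d_k=g^{(p_k)}(t_k)$ are positive and invertible. Put
$$
h_i=\bigoplus_k d_k^{-1/2}\,g_i^{(p_k)}(t_k)\,d_k^{-1/2}.
$$
Then $h_i\geq0$ and $\sum_ih_i=1$. Moreover, $\psi_Z$ is cp if and only if $\sum_iZ_{ii}\otimes h_i\geq0$.

Choose a basis $e_1,\dots,e_r$ of $E$ consisting of positive elements with $g(e_l)=1$. For $\eps>0$ consider the inequalities
$$
0<\sum_iZ_{ii}\otimes h_i,\qquad
\varphi(e_l)<\sum_ig_i(e_l)Z_{ii}<\varphi(e_l)+2\eps1\quad(1\leq l\leq r).
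$$
Each sum is the image of $Z$ under $\id\otimes\Lambda$ for a ucp map $\Lambda$ on $M_q$. After taking direct sums, the system therefore has the form treated in Lemma \ref{compress}. If $\tilde\varphi:F\to B(H)$ is a cp extension of $\varphi$, then $Z=\operatorname{diag}(\tilde\varphi(f_i))+\eps1$ is a solution. So there is a solution $Z\in M_q(\cl S)$. The map $\psi_Z:F\to\cl S$ is cp, and $\|\psi_Z(e_l)-\varphi(e_l)\|\leq2\eps$ for all $l$.

(2)$\Leftrightarrow$(3): This is Lemma \ref{witt} for $M_q(B(H))$.

(3)$\Leftrightarrow$(4): The ucp maps $(\bb B\oplus\bb B)/J\to M_n$ are precisely the maps
$$
(s,t)+J\mapsto\tfrac12\big(\beta(s)+\alpha(t)\big)
$$
with $\alpha,\beta$ ucp. A self-adjoint element $u$ of $M_q(\cl S)\otimes_{min}((\bb B\oplus\bb B)/J)$ is the image of a self-adjoint pair $(y,-x)$. It follows that $u>0$ if and only if $x\prec y$. The self-adjoint preimages of $u$ are the pairs $(y-a\otimes1,\,a\otimes1-x)$ with $a\in M_q(\cl S)$ self-adjoint. So (4) is the statement (3) with non-strict inequalities in the conclusion. Replacing $x,y$ by $x+\eps1,y-\eps1$ shows that the two versions agree.
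\end{proof}

\section{Self-Polar Forms}

In this section and the next, a \textbf{tuple} is a finite tuple of self-adjoint operators on one Hilbert space. Maps and direct sums act on tuples entrywise. A \textbf{density} is a positive operator of finite rank and trace one.

For tuples $u$ on $K$ and $v$ on $K'$ of the same length, put
$$
[u,v]=\Big\|\sum_su_s\otimes\bar v_s\Big\|,
$$
where the bar denotes the conjugate operator. This is the norm of the self-adjoint map $R\mapsto\sum_su_sRv_s$ on the Hilbert--Schmidt operators from $K'$ to $K$. If $K=K'$ and $\rho$ is a density on $K$, put
$$
\ip uv_\rho=\sum_s\tr(\rho^{1/2}u_s\rho^{1/2}v_s),\qquad\|u\|_\rho^2=\ip uu_\rho=\sum_s\|\rho^{1/4}u_s\rho^{1/4}\|_2^2.
$$
This is a real, symmetric, positive semidefinite form, so the Cauchy--Schwarz inequality holds. Its value is unchanged if $u$ and $v$ are compressed to the range of $\rho$.

\begin{lemma}\label{forms}
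Let $\phi$ be a ucp map and let $\rho,\rho'$ be densities.
\begin{enumerate}
\item $[u,v]=[v,u]$, \ $[u\oplus u',v]=\max([u,v],[u',v])$, and $[\phi(u),v]\leq[u,v]$.
\item $|\ip uv_\rho|\leq[u,v]\leq\sum_s\|u_s\|\|v_s\|$.
\item $|\ip uv_\rho-\ip uv_{\rho'}|\leq2\|\rho-\rho'\|_1^{1/2}\sum_s\|u_s\|\|v_s\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) lists standard properties of the minimal norm. For (2), note that $\rho^{1/2}$ is a unit vector in the Hilbert--Schmidt class. For (3), replace the two factors $\rho^{1/2}$ by $\rho'^{1/2}$ one at a time, and use the Powers--St{\o}rmer inequality $\|\rho^{1/2}-\rho'^{1/2}\|_2^2\leq\|\rho-\rho'\|_1$ \cite{PS}.
\end{proof}

For an elementary map $\Phi=\sum_iV_i^*(\cdot)V_i$ write $\Phi_*(d)=\sum_iV_idV_i^*$. This map sends densities to densities. The map $\Phi^\sharp$ in the next lemma is the dual map of Accardi and Cecchini \cite{AC}.

\begin{lemma}\label{dual}
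Let $\Phi:B(H)\to M_n$ be elementary, let $\sigma\in M_n$ be a density, and put $\rho=\Phi_*(\sigma)$. There is a ucp map $\Phi^\sharp:M_n\to B(H)$ such that
$$
\ip u{\Phi^\sharp(v)}_\rho=\ip{\Phi(u)}v_\sigma\qquad\mbox{and}\qquad\|\Phi^\sharp(v)\|_\rho\leq\|v\|_\sigma
$$
for all tuples $u$ on $H$ and $v$ in $M_n$.
\end{lemma}

\begin{proof}
Let $H_0$ be the finite dimensional span of the ranges of the $V_i$. The cp map $d\mapsto\Phi_*(\sigma^{1/2}d\sigma^{1/2})$ takes values in $B(H_0)$ and sends $1$ to $\rho$. By (P1) it equals $\rho^{1/2}\alpha(\cdot)\rho^{1/2}$ with $\alpha:M_n\to B(H_0)$ ucp. Put
$$
\Phi^\sharp(d)=\alpha(d)\oplus\tfrac1n\tr(d)1_{H_0^\perp}.
$$
The stated identity follows from $\tr(u\,\Phi_*(d))=\tr(\Phi(u)d)$.

The ucp map $T=\Phi\Phi^\sharp$ satisfies $\ip{Tv}{v'}_\sigma=\ip{\Phi^\sharp v}{\Phi^\sharp v'}_\rho$, so it is symmetric for $\ip\cdot\cdot_\sigma$. Suppose $\|v\|_\sigma\leq1$. The Cauchy--Schwarz inequality gives $\ip{T^kv}v_\sigma^2\leq\ip{T^{2k}v}v_\sigma$, and hence
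$$
\ip{Tv}v_\sigma^{2^k}\leq\ip{T^{2^k}v}v_\sigma\leq\sum_s\|v_s\|^2\qquad\mbox{for all }k.
$$
Therefore $\|\Phi^\sharp(v)\|_\rho^2=\ip{Tv}v_\sigma\leq1$.
\end{proof}

\section{Extensions of Non-Exact Operator Systems}

The following theorem produces matrix states $\phi_j$ on $E$ and operators $z_\Omega$ such that every approximate extension of $\phi_j$ to $z_\Omega$ reveals whether $j\in\Omega$.

\begin{theorem}\label{core}
Let $E\subset B(H)$ be a finite dimensional operator system which is not exact, and let $a=(a_1,\dots,a_m)$ be a self-adjoint basis of $E$. Then there exist
\begin{itemize}
\item constants $\eps,c\in(0,1)$,
\item ucp maps $\phi_j:E\to M_{n_j}$ and densities $\sigma_j\in M_{n_j}$, for $j\in\bb N$,
\item self-adjoint operators $z_\Omega\in B(H)$ with $\|z_\Omega\|\leq2$, for $\Omega\subset\bb N$,
\end{itemize}
with the following property. If $\phi:E+\bb Cz_\Omega\to M_{n_j}$ is ucp and $\|\phi(a_s)-\phi_j(a_s)\|<\eps$ for all $s$, then
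$$
\tr(\sigma_j\phi(z_\Omega))\geq c\ \mbox{ if }j\in\Omega,\qquad\tr(\sigma_j\phi(z_\Omega))\leq-c\ \mbox{ if }j\notin\Omega.
$$
\end{theorem}

The proof occupies the rest of this section. Note that $H$ is infinite dimensional, since $E$ is not exact.

\subsection{Constants} By a \textbf{point} we mean a tuple $\phi(a)$, where $\phi$ is a ucp map from $E$ into a matrix algebra. Direct sums of points are points.

As $E$ is not exact, there is $\delta\in(0,1)$ for which every $\phi$ violates (\ref{exact}) at some $t$ of norm one. Replacing $t$ by $\left(\begin{smallmatrix}0&t\\t^*&0\end{smallmatrix}\right)$, we may write $t=\sum_sa_s\otimes\bar b_s$ with $b_s$ self-adjoint. Thus
\begin{equation}\label{witness}
\mbox{for every point $w$ there is a matrix tuple $b$ with }[a,b]=1,\quad[w,b]\leq1-\delta.
\end{equation}

Let $C\geq1$ bound the norms of the $a_s$ and of the coordinate functionals of this basis. If $[a,b]\leq1$, then $\|b_s\|\leq C$ for all $s$. So $a$, all points, all such $b$, and all their ucp images have entries of norm at most $C$. Put
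$$
L=mC^2,\qquad\eta=\frac\delta{32L},\qquad c=\frac{\delta^2}{128L^2},
$$
and fix $\eps>0$ with
\begin{equation}\label{eps}
5L^2\eps/\eta\leq(\delta/16)^2.
\end{equation}
In particular $2L\eps\leq\delta/32$.

\subsection{Choice of the states} A \textbf{configuration} for a point $w$ is a triple $(x,b,\sigma)$ in one matrix algebra, where $x$ is a point, $\sigma$ is a density, and $b$ is a tuple with
$$
[a,b]\leq1,\qquad[w,b]\leq1-\delta.
$$
Its \textbf{value} is
$$
\ip xb_\sigma+\eta\|x\|_\sigma^2.
$$
Let $\nu(w)$ be the supremum of the values of the configurations for $w$.

\begin{lemma}\label{nu}
For every point $w$ we have $1\leq\nu(w)\leq1+\eta L$.
\end{lemma}

\begin{proof}
The upper bound follows from Lemma \ref{forms}. For the lower bound take a tuple $b$ in $M_p$ as in (\ref{witness}). After changing the sign of $b$ if necessary, there are operators $R:\bb C^p\to H$ with $\|R\|_2=1$ and $\sum_s\tr(R^*a_sRb_s)$ arbitrarily close to $1$. Write $R=U\sigma^{1/2}$ with $\sigma=R^*R$ and $U$ an isometry. Then $(U^*aU,b,\sigma)$ is a configuration for $w$, and $\ip{U^*aU}b_\sigma=\sum_s\tr(R^*a_sRb_s)$.
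\end{proof}

Let $\nu=\inf_w\nu(w)\geq1$, and fix a point $w_0$ with
\begin{equation}\label{w0}
\nu(w_0)<\nu+\eps.
\end{equation}
For $j=1,2,\dots$ choose inductively a configuration $(x_j,b_j,\sigma_j)$ for the point $w_0\oplus x_1\oplus\dots\oplus x_{j-1}$ such that
\begin{equation}\label{value}
\ip{x_j}{b_j}_{\sigma_j}+\eta\|x_j\|_{\sigma_j}^2>\nu-\eps.
\end{equation}
Write $x_j=\phi_j(a)$ with $\phi_j:E\to M_{n_j}$ ucp.

We have $[x_j,b_l]\leq[a,b_l]\leq1$ for all $j,l$, and $[x_j,b_l]\leq1-\delta$ when $j<l$. Hence
\begin{equation}\label{cross}
[x_j,b_l]+[b_j,x_l]\leq2-\delta\qquad\mbox{whenever }j\neq l.
\end{equation}

\subsection{Rigidity} Let $\cl K_j$ be the set of densities $\Phi_*(\sigma_j)$, where $\Phi:B(H)\to M_{n_j}$ is elementary and $\|\Phi(a_s)-\phi_j(a_s)\|<\eps$ for all $s$. This set is convex, and it is non-empty by (P3). For non-empty $\Omega\subset\bb N$, let $\cl K_\Omega$ be the convex hull of $\bigcup_{j\in\Omega}\cl K_j$.

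Let $\rho\in\cl K_\Omega$. Then $\rho=\sum_{j\in I}p_j(\Phi_j)_*(\sigma_j)$, where $I\subset\Omega$ is finite, $(p_j)$ is a probability vector, and $\Phi_j$ is as in the definition of $\cl K_j$. Put
$$
\Phi=\bigoplus_{j\in I}\Phi_j,\qquad\sigma=\bigoplus_{j\in I}p_j\sigma_j,\qquad x=\bigoplus_{j\in I}x_j,\qquad b=\bigoplus_{j\in I}b_j.
$$
Then $\rho=\Phi_*(\sigma)$. Using Lemma \ref{dual}, define tuples on $H$ by
$$
\tilde x=\Phi^\sharp(x),\qquad\tilde b=\Phi^\sharp(b).
$$

\begin{lemma}\label{rigid}
With this notation,
$$
\ip a{\tilde b}_\rho\geq1-\frac\delta{16}\qquad\mbox{and}\qquad\|a-\tilde x\|_\rho\leq\frac\delta{16\sqrt L}.
$$
\end{lemma}

\begin{proof}
The entries of $\Phi(a)-x$ have norm less than $\eps$. By Lemmas \ref{forms} and \ref{dual},
\begin{equation}\label{transfer}
\ip a{\tilde b}_\rho\geq\ip xb_\sigma-L\eps,\qquad\ip a{\tilde x}_\rho\geq\|x\|_\sigma^2-L\eps.
\end{equation}
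Averaging (\ref{value}) with the weights $p_j$ gives
\begin{equation}\label{lower}
\ip xb_\sigma+\eta\|x\|_\sigma^2>\nu-\eps.
\end{equation}
Since $\nu\geq1$ and $\|x\|_\sigma^2\leq L$, we get
$$
\ip a{\tilde b}_\rho\geq1-\eps-\eta L-L\eps\geq1-\delta/16.
$$

By Lemma \ref{forms}\,(1) we have $[a,\tilde b]\leq1$ and $[w_0,\tilde b]\leq1-\delta$. So compressing $(a,\tilde b,\rho)$ to the range of $\rho$ gives a configuration for $w_0$. By (\ref{w0}),
$$
\ip a{\tilde b}_\rho+\eta\|a\|_\rho^2<\nu+\eps.
$$
Subtracting (\ref{lower}) and using (\ref{transfer}), we obtain
$$
\eta\big(\|a\|_\rho^2-\|x\|_\sigma^2\big)\leq2\eps+L\eps\leq3L\eps.
$$
Finally, $\|\tilde x\|_\rho\leq\|x\|_\sigma$ by Lemma \ref{dual}. Together with (\ref{transfer}) this gives
\begin{align*}
\|a-\tilde x\|_\rho^2&=\|a\|_\rho^2-2\ip a{\tilde x}_\rho+\|\tilde x\|_\rho^2\\
&\leq\|a\|_\rho^2-\|x\|_\sigma^2+2L\eps\leq5L\eps/\eta.
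\end{align*}
Now apply (\ref{eps}).
\end{proof}

\begin{lemma}\label{apart}
Let $\Omega,\Omega'\subset\bb N$ be non-empty and disjoint. If $\rho\in\cl K_\Omega$ and $\rho'\in\cl K_{\Omega'}$, then $\|\rho-\rho'\|_1\geq2c$.
\end{lemma}

\begin{proof}
We use primes for the objects attached to $\rho'$, and put $D=\|\rho-\rho'\|_1^{1/2}$. We have $\|\tilde b'\|_\rho\leq\sqrt L$. So the Cauchy--Schwarz inequality, Lemma \ref{rigid} and Lemma \ref{forms}\,(3) give
$$
\ip{\tilde x}{\tilde b'}_\rho\geq\ip a{\tilde b'}_\rho-\frac\delta{16}\geq\ip a{\tilde b'}_{\rho'}-2LD-\frac\delta{16}\geq1-\frac\delta8-2LD.
$$
By symmetry the same bound holds for $\ip{\tilde b}{\tilde x'}_{\rho'}$. One more use of Lemma \ref{forms}\,(3) yields
$$
\ip{\tilde x}{\tilde b'}_\rho+\ip{\tilde b}{\tilde x'}_\rho\geq2-\frac\delta4-6LD.
$$

The left side is the inner product of the $2m$-tuples $(\tilde x,\tilde b)$ and $(\tilde b',\tilde x')$. These are ucp images of $(x,b)$ and $(b',x')$ respectively. By Lemma \ref{forms} and (\ref{cross}), the left side is therefore at most
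$$
\big[(x,b),(b',x')\big]\leq\max_{j\in I,\;l\in I'}\big([x_j,b_l]+[b_j,x_l]\big)\leq2-\delta.
$$
Hence $D\geq\delta/(8L)$, that is, $D^2\geq2c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{core}]
Put $z_{\bb N}=1$ and $z_\emptyset=-1$. For any other $\Omega$, Lemma \ref{apart} shows that the convex sets $\cl K_\Omega$ and $\cl K_{\bb N\setminus\Omega}$ are at distance at least $2c$ in the self-adjoint trace class. By the Hahn--Banach theorem there are a self-adjoint contraction $z\in B(H)$ and $r\in[-1,1]$ such that
$$
\tr(\rho z)\geq r+c\ \mbox{ on }\cl K_\Omega,\qquad\tr(\rho z)\leq r-c\ \mbox{ on }\cl K_{\bb N\setminus\Omega}.
$$
Put $z_\Omega=z-r1$.

Let $\phi$ be as in the statement. Extend it to $B(H)$, and approximate the extension by elementary maps $\Phi$ as in (P3). Eventually $\Phi_*(\sigma_j)\in\cl K_j$. Then
$$
\tr(\sigma_j\Phi(z_\Omega))=\tr(\Phi_*(\sigma_j)z_\Omega)
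$$
is at least $c$ if $j\in\Omega$, and at most $-c$ otherwise. These inequalities pass to the limit.
\end{proof}

\section{Nuclearity and Approximate Injectivity}

\begin{proposition}\label{large}
Let $E\subset\cl S\subset B(H)$ be operator systems, with $E$ finite dimensional and not exact. Suppose that for every self-adjoint $z\in B(H)$ the inclusion $E\to\cl S$ is a norm limit of restrictions of cp maps $E+\bb Cz\to\cl S$. Then:
\begin{enumerate}
\item Every dense subset of $\cl S$ has cardinality at least $2^{\aleph_0}$.
\item If $\cl S$ is norm closed, there is a ucp map from $\cl S$ onto $\ell^\infty$.
\item There is no separable operator system into which all finite dimensional operator subsystems of $\cl S$ admit unital complete order embeddings.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the notation of Theorem \ref{core}. By (P2) there are ucp maps $\psi_\Omega:E+\bb Cz_\Omega\to\cl S$ with $\|\psi_\Omega(a_s)-a_s\|<\eps/2$ for all $s$. Put $y_\Omega=\psi_\Omega(z_\Omega)$.

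Extend each $\phi_j$ to a ucp map $\hat\phi_j$ on $\cl S$, and define a ucp map
$$
\Theta:\cl S\to\ell^\infty,\qquad\Theta(y)_j=\tr(\sigma_j\hat\phi_j(y)).
$$
Theorem \ref{core}, applied to $\hat\phi_j\psi_\Omega$, shows that $\Theta(y_\Omega)_j$ lies in $[c,2]$ for $j\in\Omega$ and in $[-2,-c]$ for $j\notin\Omega$.

(1): For $\Omega\neq\Omega'$ we get $\|y_\Omega-y_{\Omega'}\|\geq2c$.

(2): Let $v\in\ell^\infty$ be real with $\|v\|\leq1$, and put $\Omega=\{j:v_j\geq0\}$. Then
$$
\|v-\Theta(y_\Omega/4)\|\leq1-c/4\qquad\mbox{and}\qquad\|y_\Omega/4\|\leq1/2.
$$
Repeating this step with the rescaled remainder produces a convergent series in $\cl S$ whose sum is mapped to $v$.

(3): Suppose that $\cl T$ is such a separable system. Let $\theta_\Omega$ be a unital complete order embedding of $E+\psi_\Omega(E+\bb Cz_\Omega)$ into $\cl T$. Since $\cl T^{m+1}$ is separable, there are $\Omega\neq\Omega'$ with
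$$
\|\theta_\Omega(a_s)-\theta_{\Omega'}(a_s)\|<\eps/2\ \mbox{ for all }s,\qquad\|\theta_\Omega(y_\Omega)-\theta_{\Omega'}(y_{\Omega'})\|<c.
$$
We may assume that there is $j\in\Omega\setminus\Omega'$. Choose a ucp map $\chi:\cl T\to M_{n_j}$ with $\chi\theta_\Omega=\phi_j$ on $E$. Both $\chi\theta_\Omega\psi_\Omega$ and $\chi\theta_{\Omega'}\psi_{\Omega'}$ are within $\eps$ of $\phi_j$ at every $a_s$. By Theorem \ref{core}, the state $\tr(\sigma_j\chi(\cdot))$ is at least $c$ at $\theta_\Omega(y_\Omega)$ and at most $-c$ at $\theta_{\Omega'}(y_{\Omega'})$. This is impossible, as these two elements are within $c$ of each other.
\end{proof}

\begin{theorem}\label{dich}
Let $\cl S\subset B(H)$ be an operator system that satisfies $(*)$ and is not nuclear. Then the three conclusions of Proposition \ref{large} hold, and $\cl S$ does not have osLLP.
\end{theorem}

\begin{proof}
By Proposition \ref{easy}, some finite dimensional operator subsystem of $\cl S$ is not exact. So Proposition \ref{large} applies.

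Suppose that $\cl S$ has osLLP. Write $C^*(\cl S)$ as a quotient of the full C*-algebra $C^*(\bb F)$ of a free group. The inclusion of any finite dimensional operator subsystem of $\cl S$ lifts to a ucp map into $C^*(\bb F)$, and such a lift is a complete order embedding. Its range lies in the subalgebra given by countably many of the generators, and this subalgebra embeds in $C^*(\bb F_\infty)$. Since $C^*(\bb F_\infty)$ is separable, this contradicts conclusion (3).
\end{proof}

Theorem \ref{B} is contained in Theorem \ref{dich}. We now prove the other results of the introduction.

\begin{proof}[Proof of Theorem \ref{A}]
One direction is in Proposition \ref{easy}. For operator systems, and in particular for unital C*-algebras, the other direction follows from Theorem \ref{dich}.

Let $\cl A$ be a non-unital, separable, approximately injective C*-algebra. We check $(*)$ for its unitization $\tilde{\cl A}$. Let $E\subset F$ be finite dimensional with $E\subset\tilde{\cl A}$. Let $f$ be a state on $F$ that agrees on $E$ with the character $\tilde{\cl A}\to\tilde{\cl A}/\cl A=\bb C$. If $u$ runs through an approximate unit of positive contractions in $\cl A$, then
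$$
u^{1/2}eu^{1/2}+f(e)(1-u)\longrightarrow e\qquad(e\in E).
$$
The cp map $e\mapsto u^{1/2}eu^{1/2}$ takes values in $\cl A$, so it is approximated by restrictions of cp maps $\psi:F\to\cl A$. The maps $\psi+f(\cdot)(1-u)$ verify $(*)$. Hence $\tilde{\cl A}$ is nuclear, and so is $\cl A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Combine Theorems \ref{A} and \ref{equiv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
If $\cl T$ exists, then $E$ is exact by Proposition \ref{large}\,(1). Conversely, let $E$ be exact. By Lemma \ref{factor} there are ucp maps $\alpha_k:E\to M_{r_k}$ and $\beta_k:M_{r_k}\to B(H)$ with $\beta_k\alpha_k\to\id_E$. Let $\cl T$ be the closed span of $E$ and the ranges of the $\beta_k$. Given $z$, extend each $\alpha_k$ to $E+\bb Cz$ and compose with $\beta_k$.
\end{proof}

\subsection{Examples and a question}

\begin{example}
There are separable non-nuclear C*-algebras with WEP \cite{Ki}, even with the local lifting property \cite{Pi2}. By \cite{Kav}, a unital algebra of this kind has the complete TR$(k,m)$-property for all $k$ and $m$. By Theorem \ref{C} it fails the complete OTR-property. So the passage from finitely many bounds to operator coefficients is a real strengthening.
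\end{example}

\begin{example}
The four dimensional operator system
$$
\bb C^5/\operatorname{span}\{(1,1,-1,-1,-1)\}
$$
is not exact \cite[Sec.~6]{Kav}, and it embeds in $\bb B$. Proposition \ref{large} therefore applies to $\bb B$, and the proof of Theorem \ref{dich} shows that $\bb B$ fails the local lifting property. This is the theorem of Junge and Pisier \cite{JP}, obtained here from the existence of a single non-exact operator system.
\end{example}

\begin{remark}
Musat and R{\o}rdam \cite{MR} use the term approximately injective for a formally stronger property. They ask that for every inclusion $\cl A\subset\cl B$ there be a net of cp contractions $\cl B\to\cl A$ converging pointwise to the identity on $\cl A$. Nuclear algebras have this property, and it implies that of Effros and Haagerup. By Theorem \ref{A} the two notions coincide for separable algebras.
\end{remark}

The constants $\eps$ and $c$ in Theorem \ref{core} depend on $E$. For this reason our method does not settle the isomorphic version of Theorem \ref{A}. The extension property below appears in \cite{Pi1}, where it is considered together with exactness.

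\begin{question}
Let $X$ be a separable operator space and let $\lambda\geq1$. Suppose that, for all finite dimensional operator spaces $E\subset F$, every complete contraction $E\to X$ extends to a map $F\to X$ of cb norm at most $\lambda$. Must $X$ be exact with some constant?
\end{question}

\end{document}
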